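\documentclass[reqno]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Scattering or blow-up for the supercritical INLS equation]{Scattering or finite time blow-up for all radial solutions of the focusing cubic INLS equation in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing energy-supercritical equation
$$
iu_t+\Delta u+|x|^{-b}|u|^2u=0,\qquad x\in\R^N,
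$$
with $0\le b<1$ and $N+b>11/2$. This range contains the classical cubic Schr\"odinger equation in every dimension $N\geq6$. We show that every radial solution in $H^s(\R^N)$, $\frac N2<s<\frac N2+1-b$, either blows up in finite time or scatters. There is no condition on the size of the data and no a priori bound on the solution. In particular, in this class there are no breathers, there is no blow-up in infinite time, and the solutions on the boundary of the scattering region blow up in finite time. The proof rests on a Morawetz inequality with reversed sign, which gives scale invariant bounds for every global solution, and on a rigidity theorem derived from a third order virial identity.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this article is the long time behavior of solutions to the Cauchy problem for the focusing inhomogeneous nonlinear Schr\"odinger (INLS) equation
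\begin{equation}\label{INLS}
\begin{cases}
i\partial_tu+\Delta u+|x|^{-b}|u|^\alpha u=0,& t\in\R,\ x\in\R^N,\\
u(0,x)=u_0(x),
\end{cases}
\end{equation}
where $b\geq0$. The case $b=0$ is the usual NLS equation. Variable coefficients occur in models for laser beams in a nonuniform plasma \cite{Gill}.

The equation is invariant under $u\mapsto R^{\sigma}u(R^2t,Rx)$, with $\sigma=\frac{2-b}{\alpha}$, and this scaling preserves the $\dot H^{s_c}$ norm for $s_c=\frac N2-\sigma$. The flow conserves the mass and the energy,
$$
M[u]=\int|u|^2dx,\qquad E[u]=\frac12\int|\nabla u|^2dx-\frac1{\alpha+2}\int|x|^{-b}|u|^{\alpha+2}dx.
$$
We write $U(t)=e^{it\Delta}$.

\begin{definition}
A solution $u$ defined for all $t\geq0$ scatters in $H^s$ if $\|u(t)-U(t)\phi^+\|_{H^s}\to0$ as $t\to+\infty$, for some $\phi^+\in H^s(\R^N)$.
\end{definition}

The basic question of the large data theory is which global solutions scatter. Let us recall what is known when $0<s_c<1$. Let $Q$ be the ground state of $\Delta Q-Q+|x|^{-b}Q^{\alpha+1}=0$. Following Kenig-Merle \cite{KM} and Holmer-Roudenko \cite{HR}, Farah-Guzm\'an \cite{FG} proved, for a range of $b$ and $\alpha$, that radial $H^1$ solutions scatter provided that
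\begin{equation}\label{threshold}
\begin{aligned}
E[u_0]^{s_c}M[u_0]^{1-s_c}&<E[Q]^{s_c}M[Q]^{1-s_c},\\
\|\nabla u_0\|_{L^2}^{s_c}\|u_0\|_{L^2}^{1-s_c}&<\|\nabla Q\|_{L^2}^{s_c}\|Q\|_{L^2}^{1-s_c}.
\end{aligned}
\end{equation}
The range was enlarged and the symmetry removed in \cite{Campos,MMZ,CFGM}. See Yang \cite{Yang} for blow-up in the 3D cubic NLS equation when the second inequality is reversed. Outside \eqref{threshold} there are dichotomies slightly above the threshold \cite{NS}, or under conditions on the variance \cite{DR,CC}. For bounded NLS solutions of arbitrary size, Tao \cite{Tao1,Tao2} obtained a decomposition into a free wave and a localized part. Whether the localized part consists of standing waves is the soliton resolution problem.

When $s_c>1$, the Pohozaev identity shows that there is no ground state. One may then hope for a dichotomy with no threshold at all: every solution with regular, decaying data scatters or blows up in finite time. A statement of this kind holds for the radial supercritical heat equation, see Matano-Merle \cite{MM1,MM2}. For dispersive equations the obstacle is that the conserved quantities do not control small scales. Accordingly, the standard scattering results \emph{assume} that the critical Sobolev norm stays bounded. This is so for the defocusing NLS and INLS equations (Killip-Visan \cite{KV}, Liu-Xu \cite{LX}) and for the radial focusing wave equation (Duyckaerts-Kenig-Merle \cite{DKM1}, Dodson-Lawrie \cite{DL}). For the focusing supercritical NLS equation there is the further difficulty that the Morawetz inequality has no sign. In this case Duyckaerts-Kenig-Merle \cite{DKM2} studied the global existence of solutions with precompact trajectory, and type II blow-up solutions were constructed by Merle-Rapha\"el-Rodnianski \cite{MRR} and Li \cite{Li}.

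Our purpose is to prove the unconditional dichotomy for radial solutions of the cubic equation. From now on $\alpha=2$, so that $\sigma=1-\frac b2$ and $s_c=\frac{N+b}2-1$, and we suppose that
\begin{equation}\label{H}
0\le b<1,\qquad N+b>\frac{11}2,\qquad \frac N2<s<\frac N2+1-b.
\end{equation}
Thus either $N\geq6$, or $N=5$ and $b>\frac12$. The problem is locally well-posed in $H^s$ (Proposition \ref{LWP}). Here is our main result.

\begin{theorem}\label{main}
Let $\alpha=2$ and assume \eqref{H}. Let $u_0\in H^s(\R^N)$ be radial and let $u\in C([0,T^*);H^s)$ be the maximal solution of \eqref{INLS}. Then either
\begin{itemize}
\item[(i)] $T^*<\infty$ and $\|u(t)\|_{H^s}\to\infty$ as $t\to T^*$, or
\item[(ii)] $T^*=\infty$ and $u$ scatters in $H^s$.
\end{itemize}
The same alternative holds for negative times.
\end{theorem}

For $0<s_c<1$ the boundary of the scattering region contains the global solution $e^{it}Q$. In our setting it contains no global solution.

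\begin{corollary}\label{cor}
Under the same assumptions, the radial data with $T^*<\infty$ form a closed subset of $H^s$. For every radial $f\in H^s\setminus\{0\}$ there is $\lambda_*\in(0,\infty)$ such that the solution with data $\lambda f$ scatters for $0\le\lambda<\lambda_*$ and blows up in finite time for $\lambda=\lambda_*$.
\end{corollary}

\begin{remark}
Some decay of the data is necessary, since there are bounded stationary solutions which behave like $c|x|^{-\sigma}$ at infinity. If $b=0$, the proof works for all $s>N/2$. Radial symmetry and the cubic power are used in an essential way. We do not treat the remaining supercritical range $4<N+b\le11/2$, and the theorem says nothing about soliton resolution for $s_c\le1$.
\end{remark}

Scattering will be deduced from the following criterion, proved in Section 4.

\begin{proposition}[$H^s$ scattering]\label{criterion}
There is $\varepsilon_0>0$ such that a solution $u\in C([T,T^*);H^s)$, maximal to the right, with $\sup_{t}\|u(t)\|_{L^{N/\sigma,\infty}}\le\varepsilon_0$ is global and scatters in $H^s$.
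\end{proposition}

The proof of Theorem \ref{main} follows the compactness and rigidity pattern of \cite{KM,FG}, but there is no bounded critical norm to start from. Two ingredients replace it.

The first is a virial identity with a convex \emph{decreasing} weight. For radial solutions, the kinetic term and the focusing term then have the same sign, and when $s_c>3/2$ the nonlinearity absorbs the remaining linear term. This leads to the bound $|u(t,x)|\lesssim|x|^{-\sigma}$ for every global solution.

The second is a weighted form of the third order conservation law of the one dimensional cubic NLS equation \cite{ZS}. It excludes non-radiating solutions, even those which are singular at the origin.

We also use ideas from earlier work. The exterior virial estimate is that of Ogawa-Tsutsumi \cite{OT}. Morrey norms were combined with localized virial identities by Merle-Rapha\"el \cite{MR}. Tao \cite{Tao3} absorbed linear virial errors into a defocusing nonlinearity. Our choice of scales is a variant of the doubling argument of Pol\'a\v cik-Quittner-Souplet \cite{PQS}. The pairing of two Duhamel integrals, and the gain of regularity for solutions without radiation, come from \cite{CKSTT,Tao1,Tao2,KTV,KV}.

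The plan is the following. Section 2 fixes the notation and lists standard estimates. Section 3 reduces Theorem \ref{main} to the results of the later sections. Section 4 contains the virial bounds and the local theory. In Section 5 we estimate the Duhamel operator and obtain compactness. Section 6 constructs and studies a critical solution, and Section 7 shows that it vanishes. The identities used there are checked in the Appendix.

\section{Notation and preliminaries}

\subsection{Some notation}
We set $F(u)=|x|^{-b}|u|^2u$, $r=|x|$, $B_R=\{r<R\}$ and $\A=\{\frac12<r<2\}$. We write $\langle f,g\rangle=\int f\bar g$ and $\langle t\rangle=1+|t|$. Implicit constants may depend on the exponents and on the fixed solution under study. We use
$$
p_\pm=\frac{2N}{N\mp2},\qquad \mu_0=s_c-\frac34.
$$
By \eqref{H}, $N\geq5$, $s_c>\frac74$ and $\mu_0>1$.

Fix a smooth nonincreasing function $\zeta$ with $\zeta=1$ on $[0,\frac12]$ and $\zeta=0$ on $[1,\infty)$. Fix a radial $\varphi\in C_0^\infty(\A)$ with $\sum_{\lambda\in2^{\mathbb Z}}\varphi(x/\lambda)=1$ for $x\neq0$, and a real radial $\widetilde\varphi\in C_0^\infty(\{\frac14<r<4\})$ equal to $1$ on $\A$. For $k\in2^{\mathbb Z}$, $P_k$ is the Fourier multiplier with symbol $\varphi(\xi/k)$.

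\subsection{Functional spaces}
Let $L^{p,q}$ denote the Lorentz spaces. Put $\Lambda_k=P_k$ for $k\geq2$ and $\Lambda_1=1-\sum_{k\geq2}P_k$, and define
$$
\|f\|_{Y^p}^2=\sum_{k\geq1}k^{2s}\|\Lambda_kf\|_{L^{p,2}}^2,\qquad
\|u\|_{S(I)}=\|u\|_{L^\infty_IH^s}+\|u\|_{L^2_IY^{p_+}}.
$$
Note that $Y^2=H^s$. Our main norms measure $\mu\geq0$ derivatives on each annulus and scale like $\dot H^\nu$:
$$
\|f\|_{\nu,\mu}=\sup_{R>0}R^{\frac N2-\nu}\|f(R\,\cdot)\|_{H^\mu(\A)}.
$$
For a function of $(t,x)$, the same symbol includes the supremum in $t$. The norms $\|\cdot\|_{s_c,\mu}$ are invariant under the scaling of the equation.

\subsection{Basic estimates}
We use the dispersive estimate
\begin{equation}\label{disp}
\|U(t)f\|_{L^{p'}}\lesssim|t|^{-N(\frac1p-\frac12)}\|f\|_{L^p},\qquad1\le p\le2.
\end{equation}
By density and the Sobolev embedding it gives
\begin{equation}\label{lindecay}
\lim_{t\to\infty}\|U(t)f\|_{L^{N/\sigma}}=0,\qquad f\in H^s.
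\end{equation}

\begin{lemma}
{\rm(i)} (Keel-Tao \cite{KT}.) If $iv_t+\Delta v=G$ on an interval $I\ni t_0$, then
\begin{equation}\label{Str}
\|v\|_{L^\infty_IL^2}+\|v\|_{L^2_IL^{p_+,2}}\lesssim\|v(t_0)\|_{L^2}+\|G\|_{L^2_IL^{p_-,2}}.
\end{equation}
{\rm(ii)} (Dual local smoothing estimate, Constantin-Saut \cite{CS}.) If $|I|\le1$ and $G$ is supported in $I\times B_4$, then
\begin{equation}\label{smoothing}
\Big\|\int_IU(-t)G(t)\,dt\Big\|_{H^{1/2}}\lesssim\|G\|_{L^2_{t,x}}.
\end{equation}
\end{lemma}

Since $L^{p_-}\subset L^{p_-,2}$ and $L^{p_+,2}\subset L^{p_+}$, \eqref{Str} also holds with Lebesgue norms. The Sobolev embedding yields
\begin{equation}\label{Sob}
\|f\|_{s_c,\mu}\lesssim\|f\|_{\dot H^{s_c}},\qquad0\le\mu\le s_c.
\end{equation}
A radial function on $\A$, or on any other fixed annulus, is a function of one variable. Hence
\begin{equation}\label{1D}
\|f\|_{L^\infty(\A)}\lesssim\|f\|_{H^\mu(\A)}\quad(\mu>\tfrac12),\qquad
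\|f\|^2_{L^\infty(\A)}\lesssim\|f\|_{L^2(\A)}\|f\|_{H^1(\A)}.
\end{equation}
We also have the product estimate
\begin{equation}\label{Moser}
\|fg\|_{H^\mu(\A)}\lesssim\|f\|_{L^\infty(\A)}\|g\|_{H^\mu(\A)}+\|g\|_{L^\infty(\A)}\|f\|_{H^\mu(\A)}.
\end{equation}
Applied on each annulus, it shows that for $\delta\geq0$
\begin{equation}\label{Fest}
\|F(f)\|_{\nu-\delta-2,\mu}\lesssim\big\|r^{2+\delta-b}|f|^2\big\|_{L^\infty}\|f\|_{\nu,\mu}.
\end{equation}

\begin{lemma}[Virial identity]
Let $u\in C(I;H^s)$ be a radial solution, let $\psi\in C_0^\infty([0,\infty))$ be real, and put $z(t)=\int\psi(r)|u|^2dx$. Then
\begin{equation}\label{virial}
z''=\int\Big\{4\psi''|\nabla u|^2-\Big(\psi''+\frac{2s_c+1}{r}\psi'\Big)r^{-b}|u|^4-(\Delta^2\psi)|u|^2\Big\}dx.
\end{equation}
It is not required that $\psi'(0)=0$.
\end{lemma}

\begin{proof}
For weights which are smooth on $\R^N$ this is the usual identity \cite[Proposition 7.2]{FG}, because $N-1+b=2s_c+1$. In general, apply it to $\psi(0)+(1-\zeta(r/\epsilon))(\psi-\psi(0))$. The derivative of order $l\geq1$ of this weight is $O(r^{1-l})$, uniformly in $\epsilon$. As $u$ is bounded and $N\geq5$, we may let $\epsilon\to0$ by dominated convergence.
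\end{proof}

\section{Outline of the proof of Theorem \ref{main}}

Here we derive the theorem from the results of the next sections. We use the retarded Duhamel operator
$$
\D G(t)=i\int_{-\infty}^tU(t-t')G(t')\,dt',
$$
whose convergence in the sense of distributions is justified in Proposition \ref{Duh}.

\begin{definition}\label{outgoing}
An outgoing solution is a continuous radial function $v$ on $\R\times(\R^N\setminus\{0\})$ which solves $iv_t+\Delta v+F(v)=0$ there and satisfies
$$
\|v\|_{s_c,\mu_0}+\|v\|_{3/4,0}<\infty,\qquad v=\D F(v).
$$
\end{definition}

Such a solution receives no waves from infinity. It may be as singular as $r^{-\sigma}$ at the origin.

\begin{proof}[Proof of Theorem \ref{main}]
If $T^*<\infty$, then (i) holds by Proposition \ref{LWP}. Suppose $T^*=\infty$. By Proposition \ref{apriori} we have $\|u\|_{s_c,\mu_0}<\infty$. We claim that
\begin{equation}\label{decay}
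\lim_{t\to\infty}\big\|r^\sigma u(t)\big\|_{L^\infty}=0.
\end{equation}
Otherwise Proposition \ref{critical} produces, by rescaling $u$, an outgoing solution $u_c\neq0$. This contradicts Theorem \ref{rigidity}. Since $r^{-\sigma}\in L^{N/\sigma,\infty}$, \eqref{decay} and Proposition \ref{criterion} show that $u$ scatters. For negative times, consider $\bar u(-t)$.
\end{proof}

\section{Energy bounds and the Cauchy problem}

We first prove the virial bounds and then turn to the local theory. In the first part, $u\in C([0,\infty);H^s)$ is a radial solution and
$$
e=|\nabla u|^2+r^{-b}|u|^4.
$$

\begin{lemma}\label{unit}
We have $\sup_{t\geq0}\int_t^{t+1}\int_{\R^N}e\,dx\,dt'<\infty$.
\end{lemma}

\begin{proof}
Take $\psi'=2r\zeta(r/2)$ in \eqref{virial}, so that $\psi''\le2$. The radial Sobolev inequality and mass conservation give $\int_{r>1}|u|^4\lesssim\|\nabla u\|_{L^2}$. Moreover $\int r^{-b}|u|^4=2\|\nabla u\|_{L^2}^2-4E[u]$. Therefore
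$$
z''\le8\|\nabla u\|_{L^2}^2-2(N+b)\int r^{-b}|u|^4+C(1+\|\nabla u\|_{L^2})\le C'-\int e\,dx.
$$
Since $z$ is bounded, the claim for $t\geq1$ follows by integrating against a cutoff in time and moving both derivatives onto the cutoff. For $t\le1$ it holds by continuity.
\end{proof}

The next result carries this bound to all smaller scales. Define the scale invariant quantity
$$
\mathcal B(t_0,R)=R^{-2s_c}\int_{t\geq0,\ |t-t_0|\le R^2}\int_{B_R}e\,dx\,dt.
$$

\begin{proposition}[Reversed Morawetz inequality]\label{Morrey}
We have $$\sup_{t_0\geq0,\,R>0}\mathcal B(t_0,R)<\infty.$$
\end{proposition}

\begin{proof}
For $R\geq1$, Lemma \ref{unit} gives $\mathcal B\lesssim R^{2-2s_c}\le1$. For $R\le1$ and $t\le3$, the H\"older and Sobolev inequalities give $\int_{B_R}e(t)\lesssim R^{2s_c-2}$, which settles the case $t_0\le2$. We will find constants $L\geq2$ and $C$ such that
\begin{equation}\label{recursion}
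\mathcal B(t_0,R)\le C+\tfrac12\mathcal B(t_0,LR)\qquad\text{if }t_0\geq2R^2.
\end{equation}
For $t_0\geq2$ the proposition then follows by iterating \eqref{recursion} until the radius exceeds $1$.

By scaling we may take $R=1$. The constants below do not depend on $u$. Use \eqref{virial} with
$$
\psi(r)=\int_r^\infty g,\qquad g(r)=(1+r)^{-2s_c}\zeta(r/L).
$$
Since $g'\le0$,
$$
z''=\int\Big\{4|g'||\nabla u|^2+\Big(g'+\frac{2s_c+1}rg\Big)r^{-b}|u|^4-(\Delta^2\psi)|u|^2\Big\}dx.
$$
There are $c,C_0>0$, independent of $L$, such that $g\geq c$ and $|g'|\geq c$ on $[0,1]$, and
$$
g'+\frac{2s_c+1}{r}g\geq\frac gr-C_0L^{-2s_c-1}\mathbf 1_{B_L}.
$$
Also $|\Delta^2\psi|\le C_Lr^{-3}\mathbf 1_{B_L}$. On $B_1$ we use Young's inequality,
$$
C_Lr^{-3}|u|^2\le\tfrac c2r^{-1-b}|u|^4+C_L'r^{b-5}.
$$
The last term is integrable on $B_1$, because $N+b>5$. It follows that
$$
\frac c2\int_{B_1}e\le z''+C_0L^{-2s_c-1}\int_{B_L}e+C_L\int_{B_L}|u|^2+C_L.
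$$
Integrate against a cutoff $0\le\chi(t)\le1$ which equals $1$ for $|t-t_0|\le1$ and vanishes for $|t-t_0|\geq2$. We have $\int\chi z''=\int\chi''z$ and $|z|\le C_L\int_{B_L}|u|^2$. On $B_L$ we also have $C_L|u|^2\le L^{-2s_c-1}e+C_L'$. Hence
$$
\frac c2\,\mathcal B(t_0,1)\le C_L+\frac{C_0+1}{L}\,\mathcal B(t_0,L).
$$
This is \eqref{recursion} when $L$ is large.
\end{proof}

\begin{corollary}\label{half}
We have $\|u\|_{s_c,1/2}<\infty$.
\end{corollary}

\begin{proof}
The bound of Proposition \ref{Morrey} and the norm $\|u_0\|_{\dot H^{s_c}}$ are scale invariant. It is therefore enough to estimate $\|u(t_0)\|_{H^{1/2}(\A)}$ in terms of these two quantities. Let $I=[t_0-1,t_0]\cap[0,\infty)$, so that $\int_I\int_{B_8}e\lesssim1$.

The function $y(t)=\|\zeta(r/8)u(t)\|_{L^2}$ satisfies $|y'|\lesssim\|\nabla u\|_{L^2(B_8)}$. It is $O(1)$ at some point of $I$. Indeed, if $|I|=1$ we use $y^4\lesssim\int_{B_8}e$, and otherwise $0\in I$ and we use the Sobolev embedding. Thus $\sup_I\|u\|_{L^2(B_4)}\lesssim1$. By \eqref{1D},
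$$
\|\widetilde\varphi F(u)\|_{L^2}\lesssim\|u\|_{L^2(B_4)}^2\|u\|_{H^1(B_4)},
$$
and this is bounded in $L^2(I)$.

Let $\chi=1$ if $0\in I$, and $\chi(t)=t-t_0+1$ otherwise. Then $(i\partial_t+\Delta)(\chi\widetilde\varphi u)$ is bounded in $L^2(I\times\R^N)$ and supported in $B_4$. At the left end of $I$, the function $\chi\widetilde\varphi u$ is bounded in $H^{1/2}$. We conclude by \eqref{smoothing}.
\end{proof}

We now give the local theory. It depends on one product estimate.

\begin{lemma}\label{product}
If $(p,q)=(2,\frac{2N}{1-b})$ or $(p,q)=(p_+,\frac N\sigma)$, then
$$
\|r^{-b}f_1f_2f_3\|_{Y^{p_-}}\lesssim\sum_{i=1}^3\|f_i\|_{Y^p}\prod_{j\neq i}\|f_j\|_{L^{q,\infty}}.
$$
\end{lemma}

\begin{proof}
In both cases $\frac1p+\frac2q=\frac1{p_0}$, where $\frac N{p_0}=\frac N2+1-b>s$. Write $g=f_1f_2f_3$ as a sum, over dyadic $l\geq1$, of three terms in which one factor is $\Lambda_lf_i$ and the other two are truncated to frequencies $\lesssim l$. These terms have frequencies $\lesssim l$. H\"older's inequality gives
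$$
\|\Lambda_kg\|_{L^{p_0,2}}\lesssim\sum_i\sum_{l\gtrsim k}\|\Lambda_lf_i\|_{L^{p,2}}\prod_{j\neq i}\|f_j\|_{L^{q,\infty}}.
$$
By Schur's test, $\|g\|_{Y^{p_0}}$ has the required bound. This finishes the case $b=0$.

If $b>0$, then $r^{-b}\in L^{N/b,\infty}$, so $\|\Lambda_k(r^{-b}\Lambda_lg)\|_{L^{p_-,2}}\lesssim\|\Lambda_lg\|_{L^{p_0,2}}$. When $l\ll k$, only the frequencies $\sim k$ of $r^{-b}$ contribute. By homogeneity their $L^{p_-,2}$ norm is $ck^{-N/p_0}$, while $\|\Lambda_lg\|_{L^\infty}\lesssim l^{N/p_0}\|\Lambda_lg\|_{L^{p_0,2}}$. So in this case we gain the factor $(l/k)^{N/p_0}$. Since $0<s<N/p_0$, Schur's test gives $\|r^{-b}g\|_{Y^{p_-}}\lesssim\|g\|_{Y^{p_0}}$.
\end{proof}

Applying \eqref{Str} to each $\Lambda_k$, we obtain for $t_0\in I$
\begin{equation}\label{nonlinear}
\Big\|\int_{t_0}^tU(t-t')F(u)\,dt'\Big\|_{S(I)}\lesssim\min\Big\{|I|^{\frac12}\|u\|_{L^\infty_IH^s}^3,\ \|u\|^2_{L^\infty_IL^{N/\sigma,\infty}}\|u\|_{L^2_IY^{p_+}}\Big\}.
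\end{equation}

\begin{proposition}[Local theory]\label{LWP}
For $u_0\in H^s$ there is a unique maximal solution $u\in C([0,T^*);H^s)$. It has finite $S(I)$ norm on compact intervals, depends continuously on $u_0$, and is radial if $u_0$ is. If $T^*<\infty$, then $\|u(t)\|_{H^s}\to\infty$ as $t\to T^*$.
\end{proposition}

\begin{proof}
The first bound in \eqref{nonlinear}, and its trilinear version for differences, make the Duhamel map a contraction on a ball of $C([0,T];H^s)$ for $T\sim\|u_0\|_{H^s}^{-4}$. The assertions follow in the usual way.
\end{proof}

\begin{proof}[Proof of Proposition \ref{criterion}]
For small $\varepsilon_0$, the second bound in \eqref{nonlinear} gives
\begin{equation}\label{Sbound}
\|u\|_{S([T,T'])}\le C\|u(T)\|_{H^s}\qquad\text{for all }T'<T^*.
\end{equation}
Thus $T^*=\infty$ and $u\in L^2([T,\infty);Y^{p_+})$. By \eqref{nonlinear} again, $U(-t)u(t)$ is Cauchy in $H^s$ as $t\to\infty$.
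\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}, assuming Theorem \ref{main}]
We check that the set of scattering data is open. Let $u$ scatter, let $K=1+\sup_t\|u(t)\|_{H^s}$, and let $\delta>0$. By \eqref{lindecay} and continuous dependence, there is $T$ such that every solution $\tilde u$ with data close enough to $u_0$ satisfies
$$
\|\tilde u(T)\|_{H^s}\le K,\qquad\sup_{t\geq0}\|U(t)\tilde u(T)\|_{L^{N/\sigma}}\le\delta.
$$
Put $y(t)=\sup_{[T,t]}\|\tilde u\|_{L^{N/\sigma}}$. As long as $y\le\varepsilon_0$, \eqref{nonlinear} and \eqref{Sbound} give $y\le\delta+CKy^2$. For small $\delta$, continuity yields $y\le2\delta\le\varepsilon_0$ on the whole lifespan. So $\tilde u$ scatters.

By Theorem \ref{main}, the radial blow-up data are the complement of this open set. Small data scatter, since $0$ does. A scattering solution has nonnegative energy, because $\int r^{-b}|u|^4\lesssim\|r^\sigma u\|_{L^\infty}^2\|\nabla u\|_{L^2}^2\to0$ by Hardy's inequality and \eqref{decay}. Since $E[\lambda f]<0$ for large $\lambda$, there is a least $\lambda_*>0$ for which $\lambda_*f$ does not scatter.
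\end{proof}

\section{Duhamel estimates and compactness}

Waves of frequency $k$ cross a ball of radius $R$ in time $R/k$. We now express this fact in the norms $\|\cdot\|_{\nu,\mu}$, and use it to improve Corollary \ref{half}.

\begin{proposition}\label{Duh}
Let $2-\frac N2<\nu<\frac N2$, $\mu\geq0$ and $\mu>\nu-1$. Let $G$ be a function on $\R\times\R^N$ with $\|G\|_{\nu-2,\mu}\le1$.
\begin{itemize}
\item[(i)] There is $\delta>0$ such that $|\langle U(\tau)G(t),f\rangle|\le C_f\langle\tau\rangle^{-1-\delta}$ for all $f\in C_0^\infty(\R^N)$ and $t,\tau\in\R$. In particular $\D G(t)$ is a well defined distribution.
\item[(ii)] If $0\le\mu'<\nu-\frac12$, then $\|\D G\|_{\nu,\mu'}\lesssim1$.
\item[(iii)] If $\int_\R P_kU(t-t')G(t')\,dt'=0$ for all $t$ and all $k>0$, then $\|\D G\|_{\nu,\mu+1/2}\lesssim1$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $\theta=\mu+1-\nu>0$ and $G_\lambda=\varphi(x/\lambda)G$ for $\lambda\in2^{\mathbb Z}$. Then
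\begin{equation}\label{L1}
\|G_\lambda(t)\|_{L^1}\lesssim\lambda^{\frac N2+\nu-2},\qquad\|G_\lambda(t)\|_{\dot H^\mu}\lesssim\lambda^{-1-\theta}.
\end{equation}
The first exponent lies in $(0,N)$. So $G(t)$ is locally integrable, and $G(t)=\sum_kP_kG(t)$ in $\mathcal S'$.

\emph{Step 1. Unit frequency.} Let $\Pi$ be a multiplier with symbol in $C_0^\infty(\A)$, and let $R\geq1$. For $\lambda\le1$ we bound $\Pi G_\lambda$ in $L^2\cap L^{p_-}$ by $\|G_\lambda\|_{L^1}$. For $\lambda\geq1$ we have
\begin{equation}\label{pieces}
\|\Pi G_\lambda\|_{L^2}\lesssim\lambda^{-1-\theta},\qquad\|\Pi G_\lambda\|_{L^{p_-}}\lesssim\lambda^{-\theta}.
\end{equation}
The second bound follows from the first by H\"older's inequality on $B_{4\lambda}$, and from the rapid decay of the kernel of $\Pi$ outside $B_{4\lambda}$. Summing in $\lambda$,
\begin{equation}\label{PiG}
\|\Pi G(t)\|_{L^2}+\|\Pi G(t)\|_{L^{p_-}}\lesssim1.
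\end{equation}

By non-stationary phase, the kernel $K_\tau$ of $\Pi U(\tau)$ satisfies $|K_\tau(x)|\lesssim_n\langle\tau\rangle^{-n}$ for $|x|\le|\tau|/2$ and every $n$. Let $|\tau|\geq16R$. In view of \eqref{L1}, the pieces with $\lambda\le|\tau|/8$ contribute $O(|\tau|^{-n})$ to $\Pi U(\tau)G$ in $L^2(B_{4R})$. For the other pieces we use \eqref{pieces}. Hence
\begin{equation}\label{far}
\|\Pi U(\tau)G(t)\|_{L^2(B_{4R})}\lesssim|\tau|^{-1-\theta},\qquad|\tau|\geq16R.
\end{equation}
On $0\le\tau\le16R$ we apply \eqref{Str} and \eqref{PiG}. Together these give
\begin{equation}\label{oneside}
\|\D\Pi G(t)\|_{L^2(B_{4R})}\lesssim R^{1/2}.
\end{equation}

\emph{Step 2. Unit frequency without radiation.} Suppose that $\int_\R\Pi U(t-t')G(t')\,dt'=0$. We claim that
\begin{equation}\label{twoside}
\|\widetilde\varphi(\cdot/R)\,\D\Pi G(t)\|_{L^2}\lesssim R^{-\theta}.
\end{equation}
Let $G^{\rm in}=\sum_{\lambda\le R/16}G_\lambda$, which is supported in $B_{R/8}$, and let
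$$
a_\pm=\widetilde\varphi(\cdot/R)\int_0^{16R}\Pi U(\pm\tau)G^{\rm in}(t\mp\tau)\,d\tau.
$$
We have $\|\Pi(G-G^{\rm in})\|_{L^2}\lesssim R^{-1-\theta}$. With \eqref{far}, this shows that in $L^2$
$$
\widetilde\varphi(\cdot/R)\,\D\Pi G(t)=ia_++O(R^{-\theta}),\qquad a_++a_-=O(R^{-\theta}).
$$
So \eqref{twoside} will follow if $\langle a_+,a_-\rangle=O(R^{-n})$ for every $n$. By \eqref{L1} it is enough to prove this bound for
$$
\int\widetilde\varphi(x/R)^2K_\tau(x-y)\overline{K_{-\tau'}(x-y')}\,dx,
$$
uniformly for $|y|,|y'|\le R/8$ and $0\le\tau,\tau'\le16R$. Rescale $x,y,y',\tau,\tau'$ by $R$. We obtain $R^N$ times an oscillatory integral in $(x,\xi,\xi')$, with a fixed compactly supported amplitude and with phase
$$
R\big[(x-y)\cdot\xi-\tau|\xi|^2-(x-y')\cdot\xi'-\tau'|\xi'|^2\big].
$$
At a critical point, $\xi=\xi'$, $x=y+2\tau\xi$ and $y'=x+2\tau'\xi$. Then $x$ lies on the segment $[y,y']$, so $|x|\le\frac18$, which is outside the support of $\widetilde\varphi$. The parameters range over a compact set, so non-stationary phase gives the required bound.

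\emph{Step 3. Summation.} We apply the previous steps to $k^{\nu-2-\frac N2}G(t/k^2,x/k)$, which has the same norm as $G$, with $R=\max\{1,k\}$.

For (i) we may assume by scaling that $f$ is supported in $B_1$. If $k\le1$, we use \eqref{PiG} and \eqref{far} for $\Pi=\partial^aP_1$, together with the Sobolev embedding. If $k\geq1$, we use them for $\Pi=\Delta^{-n}P_1$ and let $\Delta^n$ fall on $f$. We get
$$
|\langle P_kU(\tau)G(t),f\rangle|\le C_{f,n}
\begin{cases}
k^{\frac N2+2-\nu}\langle k^2\tau\rangle^{-1-\theta},&k\le1,\\
k^{2-\nu-2n}\langle\tau\rangle^{-1-\theta},&k\geq1.
\end{cases}
$$
Summing in $k$ gives (i) for any $0<\delta<\min\{\theta,\frac N4-\frac\nu2\}$. It also shows that $\D G=\sum_kv_k$, where $v_k=\D P_kG$.

For (ii) and (iii) it suffices, by scaling, to estimate $\D G(t)$ on $\A$. For each multi-index $a$, \eqref{oneside} gives
$$
\|\partial^av_k\|_{L^\infty(\A)}\lesssim k^{\frac N2-\nu}\quad(k\le1),\qquad
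\|\partial^av_k\|_{L^2(\A)}\lesssim k^{|a|-\nu+\frac12}\quad(k\geq1).
$$
By interpolation, $\|v_k\|_{H^{\mu'}(\A)}\lesssim k^{\mu'-\nu+1/2}$ for $k\geq1$, and (ii) follows. In case (iii), \eqref{twoside} improves the second bound to $k^{|a|-\nu-\theta}=k^{|a|-\mu-1}$. Thus $\|v_k\|_{H^{\mu+1/2}(\A)}\lesssim k^{-1/2}$ for $k\geq1$, which is summable.
\end{proof}

\begin{proposition}[Scale invariant a priori bound]\label{apriori}
Every radial solution $u\in C([0,\infty);H^s)$ satisfies $\|u\|_{s_c,\mu_0}<\infty$. In particular $|u(t,x)|\lesssim|x|^{-\sigma}$, uniformly in $t$.
\end{proposition}

\begin{proof}
Let $\mu_1=s_c-\frac58$ and $X_T=1+\sup_{0\le t\le T}\|u(t)\|_{s_c,\mu_1}$. This is finite by \eqref{Sob}. By Corollary \ref{half}, \eqref{1D} and interpolation on each annulus, we have for $t\le T$ and any fixed small $\epsilon>0$
$$
\|r^\sigma u(t)\|_{L^\infty}\lesssim X_T^\epsilon,\qquad\|u(t)\|_{s_c,\mu_0}\lesssim X_T^{\mu_0/\mu_1}.
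$$
On $[0,T]$ we have $u=U(t)u_0+\D(\mathbf 1_{[0,T]}F(u))$. Since $s_c-1<\mu_0<\mu_1<s_c-\frac12$, the estimates \eqref{Sob}, \eqref{Fest} and Proposition \ref{Duh}(ii) give
$$
X_T\lesssim1+X_T^{2\epsilon+\mu_0/\mu_1},
$$
uniformly in $T$. The exponent is less than $1$ for small $\epsilon$, so $X_T$ is bounded.
\end{proof}

Below, \emph{local convergence} means uniform convergence on compact subsets of $\R\times(\R^N\setminus\{0\})$.

\begin{lemma}[Compactness]\label{compact}
Let $v_n$ be continuous radial solutions on $(-T_n,\infty)\times(\R^N\setminus\{0\})$, extended by zero to earlier times, where $T_n\to\infty$ or $T_n=\infty$. Suppose that $\|v_n\|_{s_c,\mu_0}\le C$. Then a subsequence converges locally to a solution $v$ with $\|v\|_{s_c,\mu_0}\le C$. Along this subsequence, $v_n(t)\to v(t)$ and $\D F(v_n)(t)\to\D F(v)(t)$ as distributions on $\R^N$, for every $t$.
\end{lemma}

\begin{proof}
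On each fixed annulus, $v_n$ is bounded in $H^1$ and $\partial_tv_n$ is bounded in $H^{-1}$. The first assertion follows from \eqref{1D} and the Arzel\`a-Ascoli theorem. We have $|v_n|\lesssim r^{-\sigma}$ and $|F(v_n)|\lesssim r^{-2-\sigma}$, so $v_n(t)$ and $F(v_n(t))$ converge in $\mathcal S'$. Finally, $\|F(v_n)\|_{s_c-2,\mu_0}\lesssim1$ by \eqref{Fest}. Proposition \ref{Duh}(i) therefore lets us pass to the limit in $\D$ by dominated convergence.
\end{proof}

\section{Critical solution}

We first construct a nonzero outgoing solution when \eqref{decay} fails. We then show that the limits of an outgoing solution as $t\to-\infty$ do not radiate, and that they are smooth and decaying away from the origin.

\begin{proposition}[Existence of $u_c$]\label{critical}
Let $u\in C([0,\infty);H^s)$ be a radial solution for which \eqref{decay} fails. Then there is an outgoing solution $u_c\neq0$.
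\end{proposition}

\begin{proof}
Fix $0<\varepsilon<\limsup_{t\to\infty}\|r^\sigma u(t)\|_{L^\infty}$, to be chosen small. Call $(t,r)$ \emph{active} if $r^\sigma|u(t,r)|\geq\varepsilon$. There are active points with arbitrarily large $t$. Mass conservation, Proposition \ref{apriori} and \eqref{1D} give $r^\sigma|u(t,r)|\lesssim r^{-s_c/2}$. So all active points satisfy $r\le R_*$, for some $R_*$.

\emph{Step 1. Choice of the scales.} Given $n$, start from an active point with $t\geq n+2nR_*^2$. Whenever there is an active $(t',r')$ with $r'\geq2r$ and $|t'-t|\le nr^2$, replace $(t,r)$ by $(t',r')$. The radius at least doubles at each step. Hence the process stops, and the time changes by less than $2nR_*^2$ in total. We end at an active point $(t_n,r_n)$ with $t_n\geq n$. The solutions
$$
u_n(t,x)=r_n^\sigma u(t_n+r_n^2t,r_nx),\qquad t\geq-t_n/r_n^2,
$$
satisfy $|u_n(0,x)|\geq\varepsilon$ for $|x|=1$, and $|u_n|\le\varepsilon r^{-\sigma}$ for $r\geq2$, $|t|\le n$.

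By Proposition \ref{apriori} and Lemma \ref{compact}, a subsequence converges locally to a solution $u_c\neq0$. It satisfies $\|u_c\|_{s_c,\mu_0}\le\|u\|_{s_c,\mu_0}$ and
\begin{equation}\label{smallout}
|u_c(t,x)|\le\varepsilon r^{-\sigma}\qquad(r\geq2,\ t\in\R).
\end{equation}
The difference $u_n(t)-\D F(u_n)(t)$ is a rescaling of $U(t_n+r_n^2t)u_0$. It tends to $0$ in $L^{N/\sigma}$ by \eqref{lindecay}. Therefore $u_c=\D F(u_c)$.

\emph{Step 2. Localization.} It remains to show that $\|u_c\|_{3/4,0}<\infty$. Write $u_c=h+\mathcal Tu_c$, where
$$
h=\D\big(\zeta(r/16)F(u_c)\big),\qquad\mathcal Tf=\D(Wf),\qquad W=(1-\zeta(r/16))r^{-b}|u_c|^2.
$$
Consider the two pairs $(\nu,\mu)=(s_c,\mu_0)$ and $(\nu,\mu)=(\frac34,0)$. Both satisfy $\mu=\nu-\frac34$, so Proposition \ref{Duh}(ii) applies with $\mu'=\mu$. Since $\zeta(r/16)$ has bounded support and $s_c>\frac34$, we get $\|h\|_{\nu,\mu}<\infty$ for both pairs.

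An annulus $R\A$ which meets the support of $W$ lies in $\{r\geq2\}$. Thus \eqref{smallout} and \eqref{Moser} give $\|R^2W(t,R\,\cdot)\|_{H^{\mu_0}(\A)}\lesssim\varepsilon$, with a constant independent of $\varepsilon$. By \eqref{1D} and \eqref{Moser},
$$
\|\mathcal Tf\|_{\nu,\mu}\lesssim\|Wf\|_{\nu-2,\mu}\lesssim\varepsilon\|f\|_{\nu,\mu}
$$
for radial $f$ and both pairs. Choose $\varepsilon$ so that $\mathcal T$ has norm at most $\frac12$ in both spaces. The first pair shows that $u_c=\sum_{n\geq0}\mathcal T^nh$. The second then gives $\|u_c\|_{3/4,0}\le2\|h\|_{3/4,0}$.
\end{proof}

Let $v$ be any outgoing solution. For $R\geq1$ and $\mu\in\{0,\mu_0\}$, Definition \ref{outgoing} gives $\|v(t,R\,\cdot)\|_{H^\mu(\A)}\lesssim R^{\frac34-\frac N2+\mu}$. By interpolation this also holds for $\mu=1$. Then \eqref{1D} yields $|v|\lesssim r^{\frac54-\frac N2}$ for $r\geq1$. Since $N+b>\frac{11}2$, we deduce that
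\begin{equation}\label{potential}
r^{-b}|v|^2\lesssim\min\{r^{-2},r^{-3}\}.
\end{equation}
Thus $\|F(v(t))\|_{L^2(R\A)}\lesssim R^{-9/4}$ for $R\geq1$, while $|F(v)|\lesssim r^{-2-\sigma}\in L^{p_-}(B_1)$. Define $p\in(1,p_-)$ by $N(\frac1p-\frac12)=\frac{17}8$. H\"older's inequality gives
\begin{equation}\label{Lp}
\sup_t\|F(v(t))\|_{L^p\cap L^{p_-}}<\infty,
\end{equation}
and the contributions of $r\ll1$ and $r\gg1$ to this norm are small uniformly in $t$. By \eqref{disp}, the integral
$$
\phi_v=\int_\R U(-t)F(v(t))\,dt
$$
converges in $\mathcal S'$. We say that $v$ is \emph{non-radiating} if $\phi_v=0$.

\begin{proposition}[Finite radiation]\label{radiation}
Let $v$ be an outgoing solution. Suppose that $v(\cdot+t_n)\to\tilde v$ locally, where $t_n\to-\infty$. Then $\tilde v$ is a non-radiating outgoing solution. If $\tilde v=0$, then $v=0$.
\end{proposition}

\begin{proof}
For $l\in\mathbb Z$ put
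$$
f_l=\int_l^{l+1}U(-t)F(v(t))\,dt,\qquad c_l=\sup_{l\le t\le l+1}\|F(v(t))\|_{L^p\cap L^{p_-}}.
$$
By \eqref{Str} and \eqref{disp}, $|\langle f_l,f_{l'}\rangle|\lesssim c_lc_{l'}\langle l-l'\rangle^{-17/8}$. Fix integers $a<a'$. On $[a,a']$ we have $v=v_1+v_2$, where
$$
v_1(t)=i\int_a^tU(t-t')F(v(t'))\,dt',\qquad v_2(t)=i\sum_{l'<a}U(t)f_{l'}.
$$
The series converges in $L^2([a,a'];L^{p_+}+L^{p'})$, so it can be paired with $F(v)$. Since $F(v)\bar v$ is real,
$$
\|v_1(a')\|_{L^2}^2=2\re\int_a^{a'}\langle iF(v),v_1\rangle\,dt=-2\re\int_a^{a'}\langle iF(v),v_2\rangle\,dt.
$$
Therefore
\begin{equation}\label{double}
\Big\|\sum_{a\le l<a'}f_l\Big\|_{L^2}^2\lesssim\sum_{l'<a\le l}c_lc_{l'}\langle l-l'\rangle^{-17/8}.
\end{equation}
The right side is bounded uniformly in $a$, because $\frac{17}8>2$. Hence $\phi_v\in L^2$.

By Lemma \ref{compact} and Fatou's lemma, $\tilde v$ is outgoing. For $f\in\mathcal S$, \eqref{disp}, \eqref{Lp} and dominated convergence give
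$$
\langle\phi_{\tilde v},f\rangle=\lim_{n\to\infty}\langle U(t_n)\phi_v,f\rangle=0.
$$

Suppose now that $\tilde v=0$, and let $a_n$ be the integer part of $t_n$. Then $c_{a_n+l}\to0$ for each $l$. So the right side of \eqref{double}, with $a=a_n$, tends to $0$. Since $v=\D F(v)$, it follows that $v(a')=0$ for every integer $a'$. The same argument applies to all time translates of $v$, so $v=0$.
\end{proof}

\begin{proposition}[Regularity and decay]\label{regular}
A non-radiating outgoing solution $v$ is smooth for $r>0$, and for all $l,n\geq0$
\begin{equation}\label{symbol}
|\partial_t^l\partial_r^nv|\lesssim r^{-2l-n}\min\{r^{-\sigma},r^{3-N}\}.
\end{equation}
\end{proposition}

\begin{proof}
Suppose that $\|v\|_{\nu,\mu}<\infty$ for some $\nu\le s_c$ and $\mu\geq\mu_0$. Let $\delta\in[0,1]$ satisfy $\nu-\delta>2-\frac N2$. By \eqref{potential} and \eqref{Fest}, $\|F(v)\|_{\nu-\delta-2,\mu}<\infty$. Since $\phi_v=0$, Proposition \ref{Duh}(iii) gives $\|v\|_{\nu-\delta,\mu+1/2}<\infty$.

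Starting from $(s_c,\mu_0)$ and iterating, we find that $\|v\|_{s_c,\mu}$ and $\|v\|_{3-N/2,\mu}$ are finite for every $\mu$. This is \eqref{symbol} for $l=0$. The time derivatives are then estimated by induction from the equation, using $b+2\sigma=2$.
\end{proof}

\section{Rigidity theorem}

We first change variables so that the dispersion and the nonlinearity become those of the one dimensional cubic equation. Let
$$
\gamma=\frac{N+b-1}3,\qquad\kappa=\Big(\gamma-\frac b2\Big)\Big(2\gamma-1-\frac b2\Big).
$$
By \eqref{H},
\begin{equation}\label{range}
\frac32<\gamma<N-3,\qquad\frac32<\kappa\le\gamma(2\gamma-1).
\end{equation}
If $v$ is a smooth radial solution for $r>0$, then $w=r^{\gamma-b/2}v$ solves
\begin{equation}\label{weq}
imw_t+D^2w-\Omega w+|w|^2w=0,
\end{equation}
where
$$
D=r^\gamma\partial_r,\qquad m=r^{2\gamma},\qquad\Omega=\kappa r^{2\gamma-2}.
$$
We set $\rho=|w|^2$, $j=\im(\bar wDw)$ and $\eta=\im(\bar ww_t)$.

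\begin{proposition}[Local identities]\label{identities}
Smooth solutions of \eqref{weq} satisfy
\begin{gather}
D\eta-j_t=2\im(\overline{Dw}\,w_t),\label{I0}\\
-m\eta+\tfrac12D^2\rho-|Dw|^2-\Omega\rho+\rho^2=0,\label{I1}\\
m(j_t-D\eta)+D\big(|Dw|^2+\tfrac12\rho^2\big)-\Omega D\rho=0,\label{I2}\\
\partial_t\Psi+D\Phi+(Dm)\Big(|w_t|^2+\frac{2j^2}{m^2}\Big)+(D\Omega)\,\eta=0,\label{I3}
\end{gather}
where
$$
\Psi=m\re(\overline{Dw}\,w_t)+\tfrac12\rho j,\qquad
\Phi=\im\big(\overline{Dw}\,Dw_t+\bar w_tD^2w\big)-\tfrac12\rho\eta+\frac{2j^2}m.
$$
\end{proposition}

The proof is in the Appendix. For constant $m$ and $\Omega$, \eqref{I3} is the third order conservation law of the integrable equation. The point is that, for increasing $m$, the only nonlinear term it produces is nonnegative.

\begin{proposition}\label{average}
If $v$ is a non-radiating outgoing solution, then $v(\cdot+\tau_n)\to0$ locally for some sequence $\tau_n$.
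\end{proposition}

\begin{proof}
\emph{Step 1. Time averages.} We use the notation
$$
\av f=\lim_{n\to\infty}\frac1{T_n}\int_0^{T_n}\int_0^\infty f(t,r)\,r^{2\gamma-5}\,dr\,dt.
$$
The sequence $T_n\to\infty$ is chosen so that the finitely many averages below exist. Put
\begin{gather*}
\mathsf M=\av\rho,\qquad\mathsf K=\av{r^2|w_r|^2},\qquad\mathsf P=\av{r^{2-2\gamma}\rho^2},\\
\mathsf H=-\av{r^2\eta},\qquad\mathsf T=\av{r^4|w_t|^2}.
\end{gather*}

We multiply \eqref{I0}, \eqref{I1}, \eqref{I2} and \eqref{I3} by $r^{\gamma-2}$, $r^{-3}$, $r^{-\gamma-2}$ and $r^{-\gamma}$ respectively, integrate in $r$, and average in $t$. To justify this, let $\omega(r)=\min\{r^{4\gamma-6},r^{\gamma+1-N}\}$. By \eqref{symbol} we have $r^{2-2\gamma}\rho\lesssim1$ and $r^{2\gamma-4}|r^{2l+n}\partial_t^l\partial_r^nw|^2\lesssim\omega$. So, uniformly in $t$, all integrands are $O(\omega/r)$, all boundary terms in $r$ are $O(\omega)$, and all expressions under $\partial_t$ are $O(r\omega)$. By \eqref{range}, $4\gamma-6>0$ and $\gamma+1-N<-2$. Hence the integrals converge, the boundary terms vanish, and the time derivatives have zero average. We obtain, in this order,
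\begin{gather}
\av{r^3\im(\bar w_rw_t)}=(\gamma-1)\mathsf H,\label{A0}\\
\mathsf H+\big[(\gamma-2)(\gamma-3)-\kappa\big]\mathsf M-\mathsf K+\mathsf P=0,\label{A1}\\
(2\gamma-2)\mathsf H=2\mathsf K+\mathsf P+(2\gamma-4)\kappa\mathsf M,\label{A2}\\
\gamma\mathsf T\le(\gamma-1)\kappa\mathsf H.\label{A3}
\end{gather}
In \eqref{A3} we dropped the nonnegative term containing $j^2$.

\emph{Step 2. We show that $\mathsf M=0$.} Consider the real semidefinite inner product $(f,g)=\av{\re(\bar fg)}$ and the functions
$$
y=rw_r+(\gamma-2)w,\qquad h=ir^2w_t.
$$
Since $\av{r\rho_r}=-(2\gamma-4)\mathsf M$, we have $(w,y)=0$ and
$$
\mathsf Y:=(y,y)=\mathsf K-(\gamma-2)^2\mathsf M.
$$
Eliminating $\mathsf P$ between \eqref{A1} and \eqref{A2} gives
\begin{equation}\label{Hformula}
(2\gamma-1)\mathsf H=3\mathsf Y+\Gamma\mathsf M,\qquad\Gamma=(2\gamma-3)(\kappa+\gamma-2)>0.
\end{equation}
Moreover $(h,h)=\mathsf T$, $(w,h)=\mathsf H$ and, by \eqref{A0}, $(y,h)=-\mathsf H$.

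Suppose that $\mathsf M>0$. Then $\mathsf H>0$ by \eqref{Hformula}, and so $\mathsf Y>0$, since $(y,h)\neq0$. Bessel's inequality for the orthogonal pair $w,y$ reads
$$
\mathsf T\geq\mathsf H^2\Big(\frac1{\mathsf M}+\frac1{\mathsf Y}\Big).
$$
Combining this with \eqref{A3} and \eqref{Hformula}, we get
$$
(3\mathsf Y+\Gamma\mathsf M)\Big(\frac1{\mathsf M}+\frac1{\mathsf Y}\Big)\le\frac{(2\gamma-1)(\gamma-1)}\gamma\,\kappa=(2\gamma-3)\kappa+\frac\kappa\gamma.
$$
The left side is at least $3+\Gamma+2\sqrt{3\Gamma}$, and $\kappa/\gamma\le2\gamma-1$. Hence
$$
2\sqrt{3\Gamma}\le2\gamma-4-(2\gamma-3)(\gamma-2)=(\gamma-2)(5-2\gamma).
$$
The right side is positive only for $2<\gamma<\frac52$. In that range it is at most $\frac18$, while $\Gamma\geq\kappa>1$. This contradiction shows that $\mathsf M=0$.

\emph{Step 3.} Since $\mathsf M=0$, for each $n$ there is $\tau_n$ with
$$
\int_{\tau_n-n}^{\tau_n+n}\int_0^\infty\rho\,r^{2\gamma-5}\,dr\,dt\le\frac1n.
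$$
By Lemma \ref{compact}, $v(\cdot+\tau_n)\to0$ locally.
\end{proof}

\begin{theorem}[Rigidity]\label{rigidity}
Every outgoing solution vanishes identically.
\end{theorem}

\begin{proof}
Let $v$ be outgoing. By Lemma \ref{compact}, there is a sequence $t_n\to-\infty$ such that $v(\cdot+t_n)$ converges locally. By Proposition \ref{radiation}, the limit $\tilde v$ is outgoing and non-radiating. By Proposition \ref{average}, some translates of $\tilde v$ converge locally to $0$. A diagonal argument gives $t_n'\to-\infty$ such that $v(\cdot+t_n')\to0$ locally. The last assertion of Proposition \ref{radiation} now yields $v=0$.
\end{proof}

\section*{Appendix}

We verify \eqref{weq} and Proposition \ref{identities}.

\textbf{A.1.} Let $\beta=\gamma-\frac b2$. Then $N-1-2\beta=\gamma$, $\beta(N-2-\beta)=\kappa$ and $b+2\beta=2\gamma$. For $v=r^{-\beta}w$ we therefore have
$$
r^\beta\Delta v=w_{rr}+\frac\gamma rw_r-\frac\kappa{r^2}w=\frac{D^2w-\Omega w}{m},\qquad r^\beta F(v)=\frac{|w|^2w}m.
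$$
This gives \eqref{weq}.

\textbf{A.2.} Identity \eqref{I0} follows from the product rule. Multiply \eqref{weq} by $\bar w$. The real part is \eqref{I1}, and the imaginary part is
\begin{equation}\label{mass}
m\rho_t=-2Dj.\tag{A.1}
\end{equation}
Multiplying \eqref{weq} by $2\overline{Dw}$, taking the real part and using \eqref{I0}, we get \eqref{I2}.

\textbf{A.3.} Apply $\partial_t$ and $D$ to \eqref{weq}:
\begin{gather*}
imw_{tt}+D^2w_t+(\rho-\Omega)w_t+\rho_tw=0,\\
imDw_t+i(Dm)w_t+D^3w+(\rho-\Omega)Dw+(D\rho-D\Omega)w=0.
\end{gather*}
Multiply the first line by $\overline{Dw}$ and the second by $\bar w_t$, and add the imaginary parts. The terms containing $\rho-\Omega$ cancel, and we find
\begin{multline}\label{sum}
\partial_t\big[m\re(\overline{Dw}\,w_t)\big]+D\im\big(\overline{Dw}\,Dw_t+\bar w_tD^2w\big)\\
+(Dm)|w_t|^2+(D\Omega)\eta-\rho_tj-\eta D\rho=0.\tag{A.2}
\end{multline}
We have $\bar ww_t=\frac12\rho_t+i\eta$ and $\bar wDw=\frac12D\rho+ij$. Hence, by \eqref{I0},
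$$
\eta D\rho-\rho_tj=2\rho\im(\overline{Dw}\,w_t)=\rho(D\eta-j_t).
$$
It follows that $\eta D\rho-\rho_tj=\frac12D(\rho\eta)-\frac12(\rho j)_t$. Using also \eqref{mass},
\begin{align*}
-\rho_tj-\eta D\rho&=\tfrac12(\rho j)_t-\tfrac12D(\rho\eta)+\frac{4jDj}m\\
&=\tfrac12(\rho j)_t+D\Big(\frac{2j^2}m-\frac{\rho\eta}2\Big)+\frac{2j^2Dm}{m^2}.
\end{align*}
Substituting this in \eqref{sum} gives \eqref{I3}.

\end{document}
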